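\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,url}

\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\brac}[1]{\left( #1\right)}
\DeclareMathOperator{\lcm}{lcm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{On the sharp form of a density theorem about unit fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $A\subset\bbn$ has no finite subset whose reciprocals sum to $1$, then the set of $x$ with $\abs{A\cap[1,x]}\geq\delta x$ has logarithmic measure at most $(e^\gamma+o(1))\delta^{-1}\log(1/\delta)$. This is best possible, and we also determine the second-order term.
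\end{abstract}

\maketitle

\section{Introduction}

Call a set $A\subset\bbn$ \emph{free} if it has no finite subset $S$ with $\sum_{n\in S}\frac1n=1$. The question of how large a free set can be goes back to Erd\H{o}s and Graham \cite{EG}. Croot \cite{Cr03} showed that $\{2,3,\ldots\}$ is not a finite union of free sets, and Bloom \cite{Bl} strengthened this to a density statement. We write $A(x)=\abs{A\cap[1,x]}$.

\begin{theorem}[Bloom \cite{Bl}]\label{th-bloom}
If $A$ is free then $A(x)=o(x)$.
\end{theorem}

There is no uniform rate of decay here, since the integers in $[x/2,x]$ form a free set for every large $x$. What one can hope to bound is the number of scales, wherever they may lie, at which a free set is dense. We therefore define
\[\kappa(\delta)=\sup_{A\textrm{ free}}\ \int_{\{x\geq1\,:\,A(x)\geq\delta x\}}\frac{dx}{x}.\]
If $A(x)\geq\delta x$ then $A(y)\geq\delta y/2$ throughout $[x,2x]$, so Theorem~\ref{th-bloom} says exactly that each of these integrals is finite. Our main result evaluates their supremum to two terms.

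\begin{theorem}\label{th-dens}
As $\delta\to0$,
\[\kappa(\delta)=\brac{e^\gamma+\frac{\sqrt{2e^\gamma}+o(1)}{\sqrt{\log\log(1/\delta)}}}\frac{\log(1/\delta)}{\delta},\]
where $\gamma$ is Euler's constant.
\end{theorem}

Previous quantitative work has concentrated on $\lambda(N)$, the largest reciprocal sum of a free subset of $\{1,\ldots,N\}$. Bloom proved that $\lambda(N)\ll\frac{\log\log\log N}{\log\log N}\log N$, and the best bounds that we know of in the literature are
\[(\log\log N)^2\ll\lambda(N)\leq(\log N)^{4/5+o(1)}.\]
The upper bound is due to Liu and Sawhney \cite{LS}. The lower bound is due to Pomerance (see \cite[Appendix A]{Bl}), and Erd\H{o}s speculated that this is the true order (see \cite{EP}).

A bound for $\lambda(N)$ does not imply even Theorem~\ref{th-bloom}, because the reciprocal sum of a set of positive upper density can diverge arbitrarily slowly. In the other direction, partial summation gives $\lambda(N)\leq1+\int_0^1\min(\kappa(\delta),\log N)\,d\delta$, so Theorem~\ref{th-dens} confirms the speculation of Erd\H{o}s. Arguing directly gives a better error term, and some information about the extremal sets.

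\begin{theorem}\label{th-quant}
We have
\[\lambda(N)=\frac{e^\gamma}{2}(\log\log N)^2+O(\log\log N\log\log\log N).\]
Moreover, in any free subset of $\{1,\ldots,N\}$, those $n$ with two prime factors greater than $\log n$ have reciprocal sum $O(\log\log N\log\log\log N)$.
\end{theorem}

We suspect that the error in the formula for $\lambda(N)$ is in fact $O(1)$. We have not been able to prove this, or to remove the factor $\log\log\log N$, which comes from Lemma~\ref{lem-local}.

\subsection*{Comparison to earlier methods}
The papers \cite{Cr03,Bl,LS} count solutions by the circle method. We instead add elements one at a time and follow the growth of the set of subset sums. When the growth stalls this set has many almost-periods, and we use Fourier analysis only to study these. This way of treating subset sums goes back to Erd\H{o}s and Heilbronn \cite{EH} and Olson \cite{Ol}, and was developed by Conlon, Fox, and Pham \cite{CFP}. It produces small sets whose subset sums fill a long arithmetic progression, and such sets can be merged even when they lie at very different scales.

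Several other ingredients have precedents. The need to show that a troublesome frequency agrees with one small integer modulo most of the denominators is central to \cite{Cr03,Bl,LS}, and as in \cite{LS} we force two nearby integers to coincide by finding many common divisors. Li \cite{Li}, building on work of Tang, carries out such an analysis on a complete bipartite graph of primes, and also uses the passage from modular inverses to divisors of $h+kp$ that appears in Lemma~\ref{lem-local}. Subset sums of modular inverses are used to clear primes from denominators in \cite{Cr01,CFH}.

\subsection*{Structure of the paper}
Section~\ref{sec-main} states a structural description of free sets, Proposition~\ref{prop-main}, and derives from it the upper bounds in Theorems~\ref{th-dens} and \ref{th-quant}. The proposition is proved in Sections~\ref{sec-lem} to \ref{sec-merge}. The matching constructions are in Appendix~\ref{app}. The numerical exponents in the proofs are chosen only for convenience.

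\section{The main technical proposition}\label{sec-main}

For a finite set $A\subset\bbn$ we write
\[R(A)=\sum_{n\in A}\frac1n\quad\textrm{and}\quad\Sigma(A)=\{R(S):S\subset A\},\]
and call $R(A)$ the \emph{mass} of $A$. The largest prime factor of $n$ is $P^+(n)$, with $P^+(1)=1$, and $n$ is \emph{$y$-smooth} if $P^+(n)\leq y$.

We use without comment the prime number theorem, in the form $\pi(x)=(1+O(1/\log x))x/\log x$, and Mertens' estimates, including $\prod_{p\leq x}(1-1/p)^{-1}=e^\gamma\log x+O(1)$. We also need the following standard bounds, valid for $x\geq1$ and $y\geq2$ (see \cite[Chapters III.5 and III.6]{Te}):
\begin{align}
\#\{n\leq x:P^+(n)\leq y\}&\ll x^{1-1/(2\log y)},\label{smooth}\\
\#\{1<n\leq x:n\textrm{ has no prime factor}\leq y\}&\ll x/\log y.\label{rough}
\end{align}
Suppose that $t\geq2$ and that $h\neq0$ has at most $t$ distinct prime factors. Replacing these by the smallest primes, which are at most $t^2$, we deduce from \eqref{smooth} that
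\begin{equation}\label{divisors}
\#\{m\leq x:m\mid h\}\ll x^{1-1/(4\log t)}.
\end{equation}

There are two simple ways to build a free set. The first, which is Pomerance's, is to take so few multiples of each large prime that it can never be cancelled from a denominator. The second is to take a union of sets of mass less than $1$ built from disjoint sets of primes. The next proposition says that every free set has, up to bounded mass, a part no larger than the first method allows and a part resembling the second.

\begin{proposition}\label{prop-main}
Let $0<\epsilon\leq1/4$. Every finite free set has a partition $B\cup E\cup A_1\cup\cdots\cup A_t$ with the following properties, where the implied constants depend only on $\epsilon$.
\begin{enumerate}
\item For all $x\geq100$,
\[B(x)\leq\brac{e^\gamma\log\log x+O(\log\log\log x)}\frac{x}{\log x},\]
and only $O(x\log\log\log x/\log x)$ elements $n\leq x$ of $B$ have two prime factors greater than $\log n$.
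\item $R(E)\ll1$.
\item Each $\mu_i=R(A_i)$ satisfies $0<\mu_i\leq1+\epsilon$.
\item There are pairwise disjoint sets of primes $\cP_i$ such that, for every $n\in A_i$, both $P^+(n)$ and some other prime factor of $n$ lie in $\cP_i$, and every prime factor of $n$ outside $\cP_i$ is at most $10/(\epsilon\mu_i^2)$.
\end{enumerate}
\end{proposition}

From now on $\epsilon$ is fixed. Implied constants, and the meaning of `sufficiently large', may depend on it.

\subsection{The upper bound in Theorem~\ref{th-quant}}
Apply Proposition~\ref{prop-main}, with $\epsilon=1/4$, to a free subset of $\{1,\ldots,N\}$. By partial summation $B$ satisfies both of the required bounds, so it is enough to show that $\sum\mu_i\ll\log\log N$.

Let $W_i$ be the sum of $1/(p-1)$ over $p\in\cP_i\cap[1,N]$. If $W_i\leq1$ then property (4) gives
\[\mu_i\ll\log\brac{\frac{10}{\epsilon\mu_i^2}}\brac{e^{W_i}-1-W_i}\ll\frac{W_i^2}{\mu_i},\]
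and so $\mu_i\ll W_i$. If $W_i>1$ the same follows from (3). Since the $\cP_i$ are disjoint, $\sum W_i\ll\log\log N$, as required.\qed

\subsection{The upper bound in Theorem~\ref{th-dens}}
Here the total mass of the $A_i$ may be unbounded. However, an $A_i$ can only be dense if it owns many small primes, and these are in limited supply.

\begin{lemma}\label{lem-split}
Let the $A_i$ be as in Proposition~\ref{prop-main} and let $k$ be sufficiently large. Then $\bigcup A_i=A'\cup A''$, where
\[R(A')\leq(1+3\epsilon)\frac{\log k}{\log\log k}\quad\textrm{and}\quad A''(x)\leq\frac xk\textrm{ for all }x\geq e^k.\]
\end{lemma}
\begin{proof}
Let $h=\log k$. The \emph{class} of $i$ is the least integer $s\geq0$ with $\mu_i\geq2^{-s}/h$. Put $y_s=\exp(2^skh^3)$, and for $i$ of class $s$ let $W_i$ be the sum of $1/(p-1)$ over $p\in\cP_i\cap[1,y_s]$. Summing over one class,
\begin{equation}\label{weights}
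\sum_iW_i\leq h+s+O(\log h).
\end{equation}
Let $w_0=(1-\epsilon)\log h$ and $w_s=2^{-s/2}$ for $s\geq1$. Call $i$ \emph{heavy} if $W_i>w_s$, where $s$ is its class. The heavy $A_i$ go into $A'$. By \eqref{weights} their total mass is at most
\[(1+\epsilon)\frac{h+O(\log h)}{w_0}+O\brac{\sum_{s\geq1}\frac{2^{-s}}{h}\cdot\frac{h+s}{w_s}}=\frac{1+\epsilon}{1-\epsilon}\cdot\frac{h}{\log h}+O(1).\]

Now let $i$ be of class $s$ and not heavy. Write each $n\in A_i$ as $abc$, where $a$ has no prime factor in $\cP_i$, and $b$ and $c$ are composed of primes of $\cP_i$ which are at most $y_s$ and greater than $y_s$ respectively. By (4), the values of $a$ arising in class $s$ have reciprocal sum $\ll(s+1)\log h$. For fixed $i$, the possible $b>1$ have reciprocal sum at most $e^{W_i}-1\leq hW_i$.

Those $n$ with $c>1$ go into $A''$. By \eqref{rough} and \eqref{weights}, the number of them up to $x$ is
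\[\ll\sum_{s\geq0}(s+1)(\log h)\cdot h(h+s)\cdot\frac{x}{2^skh^3}\ll\frac{\log h}{h}\cdot\frac xk.\]
Those $n$ with $P^+(n)\leq\exp(k/h^3)$ also go into $A''$. By \eqref{smooth} there are $\ll xe^{-h^3/2}$ of them up to any $x\geq e^k$. This proves the bound for $A''$.

The remaining $n$ go into $A'$. They have $c=1$ and $b=pb'$, where $p\in\cP_i$ lies in $(\exp(k/h^3),y_s]$ and $b'>1$. Since $p$ determines $i$, their total mass is
\[\ll\sum_{s\geq0}(s+1)(\log h)(s+\log h)(e^{w_s}-1)\ll h^{1-\epsilon}(\log h)^2.\]
The lemma follows, as $(1+\epsilon)/(1-\epsilon)<1+3\epsilon$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th-dens}]
Let $h=\log(1/\delta)$ and $t_0=e^\gamma h/\delta$. Fix $c>\sqrt{2e^{-\gamma}}$ and put $s=c/\sqrt{\log h}$. We must show that $\kappa(\delta)\leq(1+s)t_0$ for all small $\delta$. If this fails then there are a finite free set $A$ and a set $F\subset[t_0,\infty)$ of measure $st_0$ such that $e^{-t}A(e^t)\geq\delta$ for all $t\in F$.

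Apply Proposition~\ref{prop-main}, and then Lemma~\ref{lem-split} with $k=t_0$. For $t\geq t_0$, the contribution of $B\cup A''$ to $e^{-t}A(e^t)$ is at most
\[f(t)=\frac{e^\gamma\log t+C\log\log t}{t}+\frac1{t_0},\]
for some constant $C$. This function is decreasing, and $f(t)=\delta t_0/t+O(\delta\log h/h)$ on $[t_0,2t_0]$. Since $R(S)=\int_0^\infty e^{-t}S(e^t)\,dt$ for any finite $S$,
\begin{align*}
R(A'\cup E)\geq\int_F(\delta-f(t))\,dt&\geq\int_{t_0}^{(1+s)t_0}(\delta-f(t))\,dt\\
&=e^\gamma h\brac{s-\log(1+s)}+O(\log h)\\
&=\brac{\frac{e^\gamma c^2}{2}+o(1)}\frac{h}{\log h}.
\end{align*}
The left-hand side is at most $(1+3\epsilon+o(1))h/\log h$. This is a contradiction if $\epsilon$ was chosen small enough in terms of $c$.
\end{proof}

\section{Technical lemmas}\label{sec-lem}

Let $\psi(\mu)=\epsilon(\mu+\mu^2)/20$. A \emph{reservoir} is a pair $(C,Q)$, consisting of a non-empty finite set $C\subset\bbn$ and a positive integer $Q$ (the \emph{modulus}), such that
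\[\Sigma(C)\supset\tfrac1Q\bbz\cap[\psi(\mu),\mu-\psi(\mu)],\quad\textrm{where }\mu=R(C).\]
The quadratic term in $\psi$ allows reservoirs to be merged any number of times.

\begin{lemma}\label{lem-merge}
Let $(C_1,Q_1)$ and $(C_2,Q_2)$ be reservoirs, with $C_1$ and $C_2$ disjoint and of masses $\mu_1,\mu_2\leq2$. If $\gcd(Q_1,Q_2)\geq10/(\epsilon\mu_1\mu_2)$ then $(C_1\cup C_2,\lcm(Q_1,Q_2))$ is a reservoir. If in addition $C_1\cup C_2$ is free then $\mu_1+\mu_2<1+\epsilon$.
\end{lemma}
\begin{proof}
Let $g=\gcd(Q_1,Q_2)$, $\mu=\mu_1+\mu_2$, and $I_j=[\psi(\mu_j),\mu_j-\psi(\mu_j)]$. Each $I_j$ has length at least $\mu_j/2\geq1/g$, and
\[\psi(\mu)-\psi(\mu_1)-\psi(\mu_2)=\epsilon\mu_1\mu_2/10\geq1/g.\]
Hence, for any $r\in[\psi(\mu),\mu-\psi(\mu)]$, the interval $I_1\cap(r-I_2)$ has length at least $1/g$. If $r$ is a multiple of $1/\lcm(Q_1,Q_2)$ then $r=r_1+r_2$ with $r_j\in\frac1{Q_j}\bbz$. Moving a multiple of $1/g$ from one summand to the other, we can arrange that $r_j\in I_j$ for both $j$, and so $r\in\Sigma(C_1\cup C_2)$. Finally $\psi(\mu)\leq\epsilon$, so if $\mu\geq1+\epsilon$ we may take $r=1$.
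\end{proof}

The following is a form of Corr\'adi's lemma.

\begin{lemma}\label{lem-corradi}
Suppose that $J$ subsets of an $n$-element set each have size at least $\rho n$, and that any two meet in at most $\rho^2n/2$ elements. Then $J\leq2/\rho$.
\end{lemma}
\begin{proof}
Let $S\geq J\rho n$ be the sum of their sizes. The Cauchy--Schwarz inequality gives $S^2/n\leq S+J^2\rho^2n/2\leq S+S^2/(2n)$, whence $S\leq2n$.
\end{proof}

Given a non-empty $\Sigma\subset\frac1Q\bbz/\bbz$, we define, for $g\in\frac1Q\bbz$ and $x\in\bbz/Q\bbz$,
\[\Delta(g)=\frac{\abs{(\Sigma+g)\setminus\Sigma}}{\abs{\Sigma}}\quad\textrm{and}\quad\nu(x)=\frac{1}{Q\abs{\Sigma}}\Big\lvert\sum_{a\in\Sigma}e^{2\pi ixa}\Big\rvert^2.\]
Replacing $\Sigma$ by $\Sigma+\{0,g\}$ multiplies its size by $1+\Delta(g)$. The function $\Delta$ is even and satisfies $\Delta(g+g')\leq\Delta(g)+\Delta(g')$. By orthogonality $\nu$ is a probability measure, and
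\begin{equation}\label{spectral}
\nu(x)\leq\frac{\abs{\Sigma}}{Q}\quad\textrm{and}\quad\Delta(g)=\sum_x\nu(x)(1-\cos2\pi xg).
\end{equation}
We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer. It is important that the next bound loses only one power of $\eta$.

\begin{lemma}\label{lem-spec}
For any $\eta>0$ we have $\nu(\{x:\|xg\|\geq\eta\})\leq\Delta(g)/\eta$.
\end{lemma}
\begin{proof}
Let $J=\lceil1/\eta\rceil$. If $\|xg\|\geq\eta$ then $\abs{\sum_{0\leq j<J}e^{2\pi ijxg}}\leq1/(2\eta)\leq J/2$. Hence, by \eqref{spectral} and subadditivity,
\[\frac J2\nu(\{x:\|xg\|\geq\eta\})\leq\sum_{0\leq j<J}\Delta(jg)\leq\frac{J(J-1)}{2}\Delta(g).\qedhere\]
\end{proof}

\begin{lemma}\label{lem-interval}
Let $0<\eta\leq1/4$ and $I=\frac1Q\bbz\cap[-\eta,\eta]$. Let $\Sigma_1,\Sigma_2\subset\frac1Q\bbz\cap[0,1/4]$ be non-empty sets, each of which (viewed modulo $1$) has $\Delta(g)\leq1/4$ for all $g\in I$. Then $\Sigma_1+\Sigma_2\supset a+I$ for some $a\in\Sigma_1+\Sigma_2$.
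\end{lemma}
\begin{proof}
Reduction modulo $1$ is injective on $[-1/4,1/2]$. By averaging, therefore, there is $a_j\in\Sigma_j$ such that $a_j+g\in\Sigma_j$ for all but at most $\abs I/4$ of the $g\in I$. Every element of $I$ has more than $\abs I/2$ representations as $g_1+g_2$ with $g_1,g_2\in I$, and one of these must have $a_j+g_j\in\Sigma_j$ for both $j$. We take $a=a_1+a_2$.
\end{proof}

\section{A Fourier analytic argument}

In this section and the next two, $L$ is a large parameter and $\ell=\log L$. We first find a reservoir in any reasonably dense set of integers which split into two factors, neither of them very small.

\begin{proposition}\label{prop-large}
Let $L$ be sufficiently large and let $U,V$ be integers with $\exp(\ell^3)\leq V\leq U\leq\exp(L^2)$. Let $A$ be a set of at least $UV/L^4$ integers, each of the form $uv$ with $u\in[U,2U)$ and $v\in[V,2V)$ coprime. Then there is $C\subset A$ such that $(C,\lcm(C))$ is a reservoir and $L^{-17}\leq R(C)\leq1$.
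\end{proposition}
\begin{proof}
Fix one such factorisation of each element, and so regard $A$ as the edge set of a bipartite graph with sides of sizes $U$ and $V$. Let $N(\cU,\cV)$ count the edges between subsets $\cU$ and $\cV$ of the two sides, and choose non-empty $\cU,\cV$ to maximise
\[N(\cU,\cV)/(\abs\cU\abs\cV)^{3/4}.\]
We discard all other vertices. Let $C$ be the set of remaining edges, $N=\abs C$, and $\alpha=L^{-16}/2$. Since $N\leq\abs\cU\abs\cV$, comparison with the whole graph gives $N^{1/4}\geq L^{-4}(UV)^{1/4}$, that is, $N\geq2\alpha UV$. In particular $\mu=R(C)$ lies in $[L^{-17},1]$. Comparison with the graph obtained by deleting one vertex shows that each $u\in\cU$ has degree at least $3N/(4\abs\cU)\geq\alpha V$. Likewise each $v\in\cV$ has degree at least $\alpha U$. By coprimality, $Q=\lcm(C)$ is also the lowest common multiple of the vertices.

Let $H=L^{40}$ and $K=HU$. Given $x\in\bbz/Q\bbz$, we say that an edge $n$ has \emph{colour} $k$ if $\abs k\leq K$ and $n\mid x-k$. An edge has at most one colour, and at most $3H$ colours appear at any $u\in\cU$. Let $\cF(x)$ be the set of uncoloured edges. Let $s(x)$ be the minimum, over $\abs k\leq K$, of the number of vertices not dividing $x-k$. We claim that
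\begin{equation}\label{inverse}
\abs{\cF(x)}\geq\alpha^2Vs(x)/100.
\end{equation}

Since $s(x)\leq2U$, in proving this we may assume that $\abs{\cF(x)}\leq\alpha N/100$. Let $\cU_k$ and $\cV_k$ be the sets of vertices on the two sides which divide $x-k$, and let $\beta=\exp(-\ell^2/13)$. If $k\neq k'$ lie in $[-K,K]$ then $k-k'$ has at most $L^3$ prime factors, so \eqref{divisors} gives
\begin{equation}\label{overlap}
\abs{\cU_k\cap\cU_{k'}}\leq\beta U\quad\textrm{and}\quad\abs{\cV_k\cap\cV_{k'}}\leq\beta V.
\end{equation}
Call $k\in[-K,K]$ \emph{popular} if $\abs{\cV_k}\geq\beta^{1/4}V$. Counting at each $u$, at most $3H\beta^{1/4}UV$ edges have an unpopular colour. By Lemma~\ref{lem-corradi} there are at most $2\beta^{-1/4}$ popular $k$. Hence, by \eqref{overlap}, at most $4\beta^{1/2}UV$ edges meet a vertex which divides $x-k$ for two popular $k$.

Removing those vertices from the popular $\cU_k$ and $\cV_k$ leaves pairwise disjoint sets, of sizes $a_k\abs\cU$ and $b_k\abs\cV$, say. As $\beta$ is smaller than any fixed power of $1/L$, these pairs of sets together span at least $(1-\alpha/50)N$ edges. By maximality and the Cauchy--Schwarz inequality,
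\[1-\frac{\alpha}{50}\leq\sum_k(a_kb_k)^{3/4}\leq\max_k(a_kb_k)^{1/4}.\]
Thus there is some $k$ with $\abs{\cU\setminus\cU_k}\leq\alpha U/10$ and $\abs{\cV\setminus\cV_k}\leq\alpha V/10$.

A vertex $u\in\cU\setminus\cU_k$ has at least $\frac9{10}\alpha V$ neighbours in $\cV_k$. No edge at $u$ has colour $k$, so by \eqref{overlap} at most $3H\beta V$ of the edges to these neighbours are coloured. Similarly, a vertex $v\in\cV\setminus\cV_k$ has at least $\frac9{10}\alpha U$ neighbours $u\in\cU_k$. If such an edge $uv$ has colour $k'$ then $k'-k=ju$ with $0<\abs j\leq2H$, and $ju\equiv x-k\pmod v$. For each $j$ this confines $u$ to one class modulo $v/\gcd(v,j)\geq V/(2H)$, so only $O(H^2U/V)$ of these edges are coloured. Every vertex not dividing $x-k$ therefore meets at least $\alpha V/2$ uncoloured edges, and \eqref{inverse} follows.

Next, $x$ is determined by a minimising $k$, the vertices not dividing $x-k$, and its residues modulo those vertices. So for every integer $s\geq1$,
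\begin{equation}\label{count}
\#\{x:s(x)\leq s\}\leq3K(5U^2)^s\leq U^{5s}.
\end{equation}
Call a non-empty $\Sigma\subset\frac1Q\bbz/\bbz$ \emph{settled} if $\nu(\{x:s(x)=0\})\geq9/10$, and put $d(\Sigma)=1+\log(Q/\abs\Sigma)$. If $\Sigma$ is not settled, let $s_0\geq1$ be the least integer with $\nu(\{x:s(x)\leq s_0\})\geq9/10$. Then \eqref{spectral} and \eqref{count} give $d(\Sigma)\leq6s_0\log U$, and so, by the minimality of $s_0$,
\begin{equation}\label{unsettled}
\sum_x\nu(x)s(x)\geq\frac{s_0}{10}\geq\frac{d(\Sigma)}{60L^2}.
\end{equation}

Order $C$ uniformly at random as $n_1,\ldots,n_N$. Let $T=\lfloor N/L\rfloor$, and for $0\leq t\leq T$ let $\Sigma_t=\Sigma(\{n_1,\ldots,n_t\})\subset[0,1/L]$. We will show that with probability $1-o(1)$ some $\Sigma_t$ is settled. Call $t$ \emph{fair} if, for every $x$, at most half of $\cF(x)$ lies among $n_1,\ldots,n_t$. A given set of $f$ edges has more than half of its members among $n_1,\ldots,n_T$ with probability at most $2^fL^{-f/2}\leq2^{-f}$. Also $\cF(x)$ is empty when $s(x)=0$. By \eqref{inverse} and \eqref{count}, the probability that $T$ is not fair is at most
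\[\sum_{s\geq1}U^{5s}2^{-\alpha^2Vs/100}=o(1).\]

Let $Y_t=d(\Sigma_t)$ if $t$ is fair and none of $\Sigma_0,\ldots,\Sigma_t$ is settled, and let $Y_t=0$ otherwise. Suppose that $Y_t\neq0$. Every $n\in\cF(x)$ has $\|x/n\|\geq H/(4V)$. Applying Lemma~\ref{lem-spec}, \eqref{inverse}, and \eqref{unsettled} to $\Sigma_t$, we obtain
\[\sum_{j>t}\Delta(1/n_j)\geq\frac{H}{4V}\sum_x\nu(x)\frac{\abs{\cF(x)}}{2}\gg\frac{H\alpha^2}{L^2}Y_t,\]
so the left-hand side is at least $2L^5Y_t$. Adding the edge $n$ decreases $d$ by $\log(1+\Delta(1/n))\geq\Delta(1/n)/2$, and $n_{t+1}$ is uniform among the unused edges. It follows that $\mathbb EY_{t+1}\leq(1-L^5/N)\mathbb EY_t$. Since $Y_0\leq1+2U\log(2U)\leq\exp(2L^2)$, we have $\mathbb EY_T=o(1)$. As $Y_T$ is either $0$ or at least $1$, some $\Sigma_t$ is indeed settled with probability $1-o(1)$.

The block $n_{T+1},\ldots,n_{2T}$ has the same distribution as $n_1,\ldots,n_T$. There are therefore disjoint $S_1,S_2\subset C$, each of size at most $T$, with $\Sigma(S_1)$ and $\Sigma(S_2)$ both settled. If $s(x)=0$ then $x\equiv k\pmod Q$ for some $\abs k\leq K$. Hence, by \eqref{spectral}, a settled set has
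\[\Delta(g)\leq\frac{2}{10}+\frac{2\pi^2}{400}<\frac14\quad\textrm{whenever}\quad\abs g\leq\eta=\frac1{20K}.\]
Let $S=S_1\cup S_2$. Lemma~\ref{lem-interval} gives $a\in\Sigma(S)$ such that $\Sigma(S)$ contains every multiple of $1/Q$ within $\eta$ of $a$.

Finally, let $r\in\frac1Q\bbz\cap[R(S),\mu-R(S)]$, so that $0\leq r-a\leq R(C\setminus S)$. Every $n\in C$ has $1/n\leq\eta$, so some element of $\Sigma(C\setminus S)$ is within $\eta$ of $r-a$. Thus $r\in\Sigma(C)$. Since $R(S)\leq2N/(LUV)\leq8\mu/L\leq\psi(\mu)$, the pair $(C,Q)$ is a reservoir.
\end{proof}

\section{Small cofactors}

We now turn to integers $pm$ with $p$ prime and $m$ very small. In this section $P$ is sufficiently large, $p\in[P,2P)$ is prime, and
\begin{equation}\label{params}
L=\log P,\qquad\ell=\log L,\qquad y=L\ell^{20},\qquad Z=\exp(\ell^4).
\end{equation}
A set of integers in $[1,Z]$ is \emph{complete} modulo $p$ if the subset sums of the inverses $\overline m$ of its elements cover $\bbz/p\bbz$. It is \emph{rich} modulo $p$ if it contains $\lceil\ell\rceil$ disjoint complete sets. We first show that a set which is not rich has few elements other than $y$-smooth numbers. This is the source of the constant $e^\gamma$.

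\begin{lemma}\label{lem-local}
Let $M<Z/2$ be a positive integer and let $\cM\subset[M,2M)$ be a set of integers with $P^+(m)>y$ for all $m\in\cM$. If $\cM$ is not rich modulo $p$ then
\[\abs\cM\ll\begin{cases}M(\log\ell)/\ell&\textrm{if }M\leq L^4,\\ M/\ell^4&\textrm{if }M>L^4.\end{cases}\]
\end{lemma}
\begin{proof}
We may assume that $M>y/2$. Let $\xi=\ell^{-8}$ and $\theta=L\ell^9/M\leq1$. Starting from $\Sigma=\{0\}\subset\frac1p\bbz/\bbz$, repeatedly choose an unused $m\in\cM$ with $\Delta(\overline m/p)\geq\theta$ and replace $\Sigma$ by $\Sigma+\{0,\overline m/p\}$. Whenever $\abs\Sigma>p/2$, start a new run from $\{0\}$ with the elements not yet used. Each run uses $O(L/\theta)$ elements, and the elements of two finished runs together form a complete set. The process therefore gets stuck within $2\lceil\ell\rceil$ runs, having used $O(\xi M)$ elements.

At this point $\nu(0)\leq1/2$. By Lemma~\ref{lem-spec}, for each unused $m$ the set of $h$ with $\|h\overline m/p\|\geq\theta/\xi$ has $\nu$-measure at most $\xi$. Hence there is $0<h<p$ such that $\|h\overline m/p\|<\theta/\xi$ for all but $O(\xi M)$ of the $m\in\cM$. For such $m$ we have $mr\equiv h\pmod p$ with $\abs r<p\theta/\xi$, and so $m$ divides one of the integers
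\[h_k=h+kp,\qquad\abs k\leq K=3L\ell^{17}.\]
Each $h_k$ is coprime to $p$ and has at most $2L$ prime factors, and $\gcd(h_k,h_{k'})$ divides $k-k'$.

It remains to count those $m=qm'\in[M,2M)$ which divide some $h_k$, where $q>y$ is prime. Note that $q$ determines $k$, since $y>2K$. We sort them according to the power of two $X$ with $m'\in[X,2X)$. Thus $X\leq2M/y$, and there are $O(\ell^4)$ values of $X$.

A non-zero $k-k'$ has at most $\ell$ distinct prime factors. By \eqref{divisors}, two different $h_k$ have at most $\rho^2X/2$ common divisors in $[X,2X)$, where
\[\rho=\rho(X)=\xi+C_0X^{-1/(8\log\ell)}\]
and $C_0$ is an absolute constant. By Lemma~\ref{lem-corradi}, at most $2/\xi$ of the $h_k$ have $\rho X$ or more divisors in $[X,2X)$. These account for $O(LX/\xi)$ values of $m$, which sums over $X$ to $O(M/\ell^{12})$.

For the other $k$, each $q$ gives at most $\rho X$ values of $m$, and there are at most $\pi(2M/X)\ll M/(X\ell)$ choices of $q$. The total is
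\begin{equation}\label{localsum}
\ll\frac M\ell\sum_X\rho(X)\ll\frac{M\log\ell}{\ell}.
\end{equation}
Suppose finally that $M>L^4$. There are only $O(KL)$ possible primes $q$, so the terms with $X\leq L$ contribute $O(KL^2)=O(M/\ell^4)$. For $X>L$ we have $\rho(X)\ll\xi$, so these terms contribute $O(M/\ell^4)$ to \eqref{localsum}.
\end{proof}

For a rich set $\cM_p$, let $Q_p=\lcm(\cM_p)$ and let
\[T_p=\Sigma(p\cM_p)\cap\tfrac1{Q_p}\bbz\]
be the set of subset sums from which $p$ has been cancelled.

\begin{lemma}\label{lem-generate}
If $g=\sum_{m\in\cM_p}c_m/(pm)$ lies in $\frac1{Q_p}\bbz$, where $c_m\in\bbz$, then $g$ is a sum of at most $6\sum\abs{c_m}$ elements of $T_p\cup(-T_p)$.
\end{lemma}
\begin{proof}
Partition $\cM_p$ into three complete sets $F_1,F_2,F_3$. Write $[u]$ for the class of $u$ in $\frac1{pQ_p}\bbz/\frac1{Q_p}\bbz$. By completeness, for each class $a$ and each $j$ we can choose $\phi_j(a)\in\Sigma(pF_j)$ in the class $a$, with $\phi_j(0)=0$. If $\{i,j,k\}=\{1,2,3\}$ and $u\in\Sigma(pF_i)$ then both
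\[u+\phi_j(a)+\phi_k(-a-[u])\quad\textrm{and}\quad\phi_j(a+[u])+\phi_k(-a-[u])\]
lie in $T_p$, and hence
\[u+\phi_j(a)-\phi_j(a+[u])\in T_p-T_p.\]
In particular $\phi_i(b)-\phi_j(b)\in T_p-T_p$ for every $b$. It follows that, for $u=1/(pm)$ with $m\in\cM_p$ and for any $a$, the number $u+\phi_1(a)-\phi_1(a+[u])$ is a signed sum of at most six elements of $T_p$. (If $m\in F_1$, take $j=2$ and then exchange $\phi_2$ for $\phi_1$ twice.) Negating shows the same for $u=-1/(pm)$.

Now write $g=u_1+\cdots+u_r$ with $r=\sum\abs{c_m}$ and each $u_t$ of one of these two forms, and let $a_t=[u_1+\cdots+u_t]$. Since $a_0=a_r=0$,
\[g=\sum_{t=1}^r\brac{u_t+\phi_1(a_{t-1})-\phi_1(a_t)}.\qedhere\]
\end{proof}

\begin{proposition}\label{prop-small}
Let $\cP$ be a set of at least $P/Z$ primes in $[P,2P)$, and for each $p\in\cP$ let $\cM_p\subset[1,Z]$ be rich modulo $p$. Then there are $\cP'\subset\cP$ and a reservoir $(C,Q')$ with $C=\bigcup_{p\in\cP'}p\cM_p$ such that
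\begin{enumerate}
\item $\exp(-\ell^9)\leq R(C)\leq1$,
\item $Q_p\mid Q'$ for all $p\in\cP'$, and
\item the elements of $C$ which do not divide $Q'$ have mass at most $R(C)/Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $X=\exp(\ell^9)$ and $N=P/X$. Completeness gives $p\leq\abs{\Sigma(\cM_p)}\leq ZQ_p+1$, so $Q_p>X$. Being $Z$-smooth, $Q_p$ has a divisor in $[X,ZX]$. By \eqref{smooth} that interval contains at most $XZ^{-20}$ integers which are $Z$-smooth. Hence some $d\geq X$ divides $Q_p$ for at least $NZ^{19}$ primes $p\in\cP$, and we keep only these.

While some $m$ lies in at least one but fewer than $NZ^{17}$ of the surviving $\cM_p$, we discard all $p$ with $m\in\cM_p$. This removes at most $NZ^{18}$ primes in total. Let $\cP'$ be what remains, let $Q$ be the lowest common multiple of the $Q_p$ with $p\in\cP'$, and let $\mu=R(C)$. Since $\abs{\cP'}\geq NZ^{18}$,
\[\frac{Z^{17}}{2X}\leq\mu\ll\frac{\log Z}{L},\]
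which gives (1).

Let $\theta=1/(NZ^{10})$. Starting from $\Sigma=\{0\}\subset\frac1Q\bbz$, repeatedly choose an unused $p\in\cP'$ and $t\in T_p$ with $\Delta(t)\geq\theta$, and replace $\Sigma$ by $\Sigma+\{0,t\}$. As $Q\leq Z^Z$, this stops after at most $2(\log Q)/\theta\leq2NZ^{12}$ steps. Perform the process a second time, starting again from $\{0\}$ with the primes not yet used. Call the two resulting sets $\Sigma_1$ and $\Sigma_2$. Both lie in $[0,1/4]$, and both have $\Delta(t)<\theta$ whenever $p$ is unused and $t\in T_p$.

Let $g\in\frac1Q\bbz$ with $\abs g\leq1/X$. At most $4NZ^{12}<NZ^{17}$ primes have been used, so we can find at most $Z$ unused primes whose sets $\cM_p$ cover $\bigcup_{p\in\cP'}\cM_p$. Then $g=\sum g_p$, summed over these primes, with $g_p\in\frac1{Q_p}\bbz$. Moving multiples of $1/d$ into one summand, we may assume that every $\abs{g_p}\leq Z/X$.

Next write $pg_p=\sum_{m\in\cM_p}c_m/m$ with $c_m\in\bbz$. Moving integers into one summand, we may assume that $0\leq c_m<m$ for all but one $m$. Since $\abs{pg_p}\leq2ZN$, it follows that $\sum\abs{c_m}\leq4Z^2N$. By Lemma~\ref{lem-generate} and subadditivity, both $\Sigma_1$ and $\Sigma_2$ satisfy
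\[\Delta(g)\leq24Z^3N\theta<1/4.\]
Lemma~\ref{lem-interval} now gives $a\in\Sigma_1+\Sigma_2$ such that $\Sigma_1+\Sigma_2$ contains every multiple of $1/Q$ within $1/X$ of $a$.

Let $Q'$ be the product of $Q$ and the unused primes of $\cP'$, so that (2) holds. The sets $p\cM_p$ with $p$ used have total mass at most $4NZ^{13}/P\leq\mu/Z$. This gives (3), and shows that $0\leq a\leq\mu/Z$.

Let $r\in\frac1{Q'}\bbz\cap[2\mu/\ell,\mu-2\mu/\ell]$, and write $r\equiv\sum b_p/p$ modulo $\frac1Q\bbz$, where the sum is over unused primes and $b_p\in\bbz$. Each $\cM_p$ has a complete subset $F_p$ with $R(F_p)\leq R(\cM_p)/\ell$. So there are subsets $S_p^-\subset F_p$ and $S_p^+\supset\cM_p\setminus F_p$ of $\cM_p$ with $R(S_p^\pm)/p\equiv b_p/p$ modulo $\frac1Q\bbz$. Change the signs in $\sum R(S_p^\pm)/p$ from minus to plus one at a time. The sum moves from at most $\mu/\ell$ to at least $\mu-\mu/\ell-\mu/Z$, in steps of size at most $Z/P\leq1/X$. At some point it therefore differs from $r-a$ by a multiple of $1/Q$ of size at most $1/X$, and so $r\in\Sigma(C)$. Since $2\mu/\ell\leq\psi(\mu)$, the pair $(C,Q')$ is a reservoir.
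\end{proof}

\section{A merging procedure}\label{sec-merge}

We can now prove the main proposition. We extract reservoirs at each scale for as long as we can, and then merge them for as long as we can. Freeness keeps their masses below $1+\epsilon$, and reservoirs which cannot be merged have nearly coprime moduli.

\begin{proof}[Proof of Proposition~\ref{prop-main}]
Let $A$ be finite and free, so that $1\notin A$. Write each $n\in A$ as $pm$ with $p=P^+(n)$. The \emph{cell} of $n$ is the pair $(P,M)$ of powers of two with $p\in[P,2P)$ and $m\in[M,2M)$. Each cell has mass at most $1$, and has parameters $L,\ell,y,Z$ given by \eqref{params}. It is \emph{small} if $M<Z/2$ and \emph{large} otherwise.

We first put into $E$ those $n$ for which $P$ is less than a sufficiently large constant, and those with $p\mid m$. These have mass $\ll1+\sum_p(\log p)/p^2\ll1$. We also put into $E$ those $n$ with $M>\exp(L^2)$, and those in large cells with $P^+(m)\leq\exp(\ell^2)$. For fixed $p$, by \eqref{smooth} and partial summation, the corresponding $m$ have reciprocal sum
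\[\ll Le^{-L/3}+\ell^2e^{-\ell^2/2}\ll1/\log p,\]
so these too have mass $O(1)$.

In each remaining large cell we remove reservoirs, using Proposition~\ref{prop-large} with $\{U,V\}=\{P,M\}$, until fewer than $PM/L^4$ elements are left. These go into $E$. There are $O(L^2)$ such cells for each $P=2^j$, so the mass added to $E$ is $\ll\sum_jj^{-2}\ll1$.

In each small cell we put into $B$ the elements with $P^+(m)\leq y$, and call these the elements \emph{of the first kind}. For each $p$ let $\cM_p$ be the set of $m$ such that $pm$ remains in the cell. If $\cM_p$ is not rich, or if $\abs{\cM_p}<M/\ell^4$, we put $p\cM_p$ into $B$ as elements \emph{of the second kind}. From what is left we remove reservoirs, using Proposition~\ref{prop-small}, until fewer than $P/Z$ primes remain. The leftover elements go into $E$. They have mass at most $1/Z$ in each cell, which sums to $O(1)$.

We now verify (1), for which we may assume that $x$ is large and ignore all $n\leq x/\log x$. Let $L_x,\ell_x,y_x,Z_x$ be given by \eqref{params} with $x$ in place of $P$. The relevant cells have $M\leq Z_x$ and $\sqrt x\leq P\leq x/M$. The number of elements of the first kind is at most
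\[\sum_{\substack{m\leq Z_x\\P^+(m)\leq y_x}}\pi(x/m)\leq\brac{1+O\brac{\frac{\ell_x^4}{L_x}}}\frac{x}{L_x}\prod_{q\leq y_x}\brac{1-\frac1q}^{-1}=\brac{e^\gamma\ell_x+O(\log\ell_x)}\frac x{L_x},\]
where $q$ runs over primes. Those with two prime factors greater than $\log n$ have $L_x/2<P^+(m)\leq y_x$, and such $m$ have reciprocal sum $O(\log\ell_x)$. By Lemma~\ref{lem-local}, the number of elements of the second kind is
\[\ll\sum_{M\leq Z_x}\sum_{P\leq x/M}\frac{PM}{L_x}\brac{\frac1{\ell_x^4}+1_{M\leq L_x^4}\frac{\log\ell_x}{\ell_x}}\ll\frac{x\log\ell_x}{L_x},\]
the sums being over powers of two. This proves (1).

The rest of $A$ is a disjoint union of reservoirs of mass at most $1$, which we call \emph{original}. We merge pairs using Lemma~\ref{lem-merge} until this is no longer possible. Since $A$ is free, all masses remain below $1+\epsilon$. Let the final reservoirs be $(C_i,Q_i)$ and put $z_i=10/(\epsilon R(C_i)^2)$. For $i\neq j$,
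\begin{equation}\label{gcd}
\gcd(Q_i,Q_j)<\frac{10}{\epsilon R(C_i)R(C_j)}\leq\max(z_i,z_j).
\end{equation}
Let $\cP_i$ be the set of primes greater than $z_i$ which divide $Q_i$. By \eqref{gcd} these sets are pairwise disjoint. The non-empty sets among
\[A_i=\{n=pm\in C_i:n\mid Q_i\textrm{ and }P^+(m)>z_i\}\]
satisfy (3) and (4). We put $\bigcup(C_i\setminus A_i)$ into $E$, and it remains to show that this has mass $O(1)$.

An element of $C_i$ which does not divide $Q_i$ does not divide the modulus of its original reservoir. Such elements lie in small cells, and have mass at most $1/Z$ in each, hence $O(1)$ in total. If $C_i$ contains an element $pm$ from a large cell then $R(C_i)\geq L^{-17}$, and so $z_i<\exp(\ell^2)<P^+(m)$. We are left with the elements from small cells which have $P^+(m)\leq z_i$.

Fix an integer $r$ and a power of two $M$. Consider those $i$ for which $C_i$ contains an original reservoir from a small cell $(P,M)$ with $r-1<\ell\leq r$. If there are any then $r$ is large and $e^{r-1}\leq M\leq\exp(r^4)$. Each such $Q_i$ has at least $M/r^4$ divisors in $[M,2M)$, and $R(C_i)\geq\exp(-r^9)$. By \eqref{gcd}, two such moduli share at most $r^{10}$ primes. By \eqref{divisors}, they have $\ll M^{1-1/(40\log r)}=o(M/r^8)$ common divisors in $[M,2M)$. Lemma~\ref{lem-corradi} shows that there are at most $2r^4$ such $i$, and hence $O(r^8)$ as $M$ varies.

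If an element of $C_i$ from one of these cells has $P^+(m)\leq z_i$ then $z_i>y>e^{r-1}$, and so $R(C_i)\ll e^{-r/2}$. The total mass of all such elements is therefore $\ll\sum_rr^8e^{-r/2}\ll1$. This proves (2).
\end{proof}

\appendix

\section{The lower bounds}\label{app}

Both constructions use a variant of Pomerance's example \cite[Appendix A]{Bl}, in which an initial segment of cofactors is replaced by all the divisors of its lowest common multiple. For large $Y$ let $D(Y)$ be the lowest common multiple of the integers up to $w=\frac12\log Y$, and let $\sigma$ be the sum of divisors function. If $p^{a_p}$ is the largest power of $p$ not exceeding $w$ then $\sum_{p\leq w}p^{-a_p-1}\ll w^{-1/2}$. Hence
\begin{equation}\label{sigma}
\sum_{m\mid D(Y)}\frac1m=\prod_{p\leq w}\frac{1-p^{-a_p-1}}{1-p^{-1}}=e^\gamma\log\log Y+O(1).
\end{equation}
Since $D(Y)=Y^{1/2+o(1)}$, we also have $\sigma(D(Y))<Y$.

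Suppose that $p\geq Y$ is prime, that a finite set $S$ contains a multiple of $p$, and that all multiples of $p$ in $S$ have the form $pm$ with $m\mid D(Y)$. Their reciprocals sum to $j/(pD(Y))$ for some $0<j\leq\sigma(D(Y))<p$, and so $R(S)$ is not an integer. We say that $S$ is \emph{obstructed} at $p$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{th-quant}]
Take all $pm$ where $p\leq\sqrt N$ is a sufficiently large prime and $m\mid D(p)$. Any non-empty subset is obstructed at the largest prime dividing one of its elements, so this subset of $\{1,\ldots,N\}$ is free. By \eqref{sigma} and partial summation its mass is $\frac{e^\gamma}2(\log\log N)^2+O(\log\log N)$.
\end{proof}

The density of a set of this kind falls below $\delta$ when $\log x$ is about $e^\gamma\delta^{-1}\log(1/\delta)$. To obtain the second term of Theorem~\ref{th-dens} we make up the shortfall at later scales using mutually coprime sets of mass just under $1$.

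\begin{proof}[Proof of the lower bound in Theorem~\ref{th-dens}]
Fix a small $\epsilon>0$ and let $\delta\to0$. Put $h=\log(1/\delta)$, $t_0=e^\gamma h/\delta$, and $Y=e^{1/\delta}$, and let
\[J=\Big\lfloor\frac{(1-\epsilon)h}{\log h}\Big\rfloor,\qquad s=\brac{\frac{2(1-2\epsilon)J}{e^\gamma h}}^{1/2},\qquad u_i=s\sqrt{i/J},\qquad t_i=(1+u_i)t_0.\]
We will build one set $A_i$ for each $\epsilon J<i\leq J$. Uniformly in this range, $u_i\asymp(\log h)^{-1/2}$ and
\begin{equation}\label{gaps}
\delta u_i(t_i-t_{i-1})\to1-2\epsilon.
\end{equation}
In particular $\delta(t_i-t_{i-1})\to\infty$.

We have $\prod_{p\leq Y^{1/4}}(1+1/p)\asymp1/\delta$, whereas $(3h^{1+\epsilon})^J=o(1/\delta)$. We can therefore greedily choose disjoint sets $\mathcal S_i$ of primes up to $Y^{1/4}$ with $\prod_{p\in\mathcal S_i}(1+1/p)\geq2h^{1+\epsilon}$. Let $\cM_i$ be the set of squarefree $m\leq Y$ composed of primes from $\mathcal S_i$. If all the squarefree products of these primes are weighted by $1/m$, the mean of $\log m$ is $\sum_{p\in\mathcal S_i}(\log p)/(p+1)\leq\frac12\log Y$. By Markov's inequality, then,
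\[h^{1+\epsilon}\leq R(\cM_i)\ll1/\delta.\]

Choose an even integer $g_i\sim R(\cM_i)/((1+\epsilon)\delta u_it_0)$, so that $h^\epsilon\leq g_i\ll1/\delta$. Writing $p_j$ for the $j$th prime, let
\[\cR_i=\{p_j\in(e^{t_{i-1}}Y^{-2},e^{t_i}]:j\equiv i\ (\mathrm{mod}\ g_i)\}.\]
Only consecutive ranges overlap, and parity separates consecutive $\cR_i$, so these sets are disjoint. Let $A_i=\{pm:p\in\cR_i,\ m\in\cM_i\}$. By \eqref{gaps},
\[R(A_i)\sim R(\cM_i)\frac{t_i-t_{i-1}}{g_it_0}\to(1+\epsilon)(1-2\epsilon)<1.\]
By the prime number theorem, uniformly for $t\in[t_{i-1},t_i]$,
\begin{equation}\label{topup}
e^{-t}A_i(e^t)\sim\frac{R(\cM_i)}{g_it_0}\sim(1+\epsilon)\delta u_i.
\end{equation}

Let $\cR$ be the set of primes greater than $Y$ lying in no $\cR_i$, and let $B=\{pm:p\in\cR,\ m\mid D(Y)\}$. For $x\geq Y^2$ we have $\cR(x)\geq(1-O(h^{-\epsilon}))x/\log x$. Hence, by \eqref{sigma},
\begin{equation}\label{base}
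e^{-t}B(e^t)\geq(1-O(h^{-\epsilon}))\frac{\delta t_0}{t}\quad\textrm{for all }t\geq3/\delta.
\end{equation}

The disjoint union $A=B\cup\bigcup A_i$ is free. Indeed, suppose that $S\subset A$ is finite and $R(S)$ is an integer. Each element of $A$ has exactly one prime factor greater than $Y$, so if $S$ met $B$ it would be obstructed at a prime of $\cR$. Elements of different $A_i$ are coprime, so each $R(S\cap A_i)$ is an integer, and hence is zero.

By \eqref{base}, $e^{-t}A(e^t)\geq\delta$ for all $t\in[0,t_0]$ outside a set of measure $O(h^{-\epsilon}t_0)=o(st_0)$. On each $[t_{i-1},t_i]$, \eqref{topup} and \eqref{base} give
\[e^{-t}A(e^t)\geq\delta\brac{1-u_i-O(h^{-\epsilon})+(1+\epsilon-o(1))u_i}\geq\delta.\]
Therefore $\kappa(\delta)\geq t_0+(1-\sqrt\epsilon-o(1))st_0$. Since
\[st_0\sim\brac{\frac{2e^\gamma(1-\epsilon)(1-2\epsilon)}{\log h}}^{1/2}\frac h\delta\]
and $\epsilon$ is arbitrary, the proof is complete.
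\end{proof}

\end{document}
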